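\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\textbf{Limits of Sure Screening for Ultra-High Dimensional Classification}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Variable screening aims to discard almost all of $p$ predictors at polynomial cost, using a sample whose size is polynomial in the sparsity $k$ and in $\log p$. Fan and Lv (2008) achieved this for linear models under conditions on the design. They asked how far iteration can relax the conditions, and whether the theory extends to generalized linear models and the hinge loss. For classification with an arbitrary design, this leads to the problem of attribute-efficient learning posed by Blum (1990). Feldman (2014) asked whether it can be solved by statistical queries, that is, by methods that use the data only through averages.

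We answer Feldman's question in the negative, with no complexity assumption. Fix any $A$, and let $k$ and $\log p/\log k$ be large enough. Then no procedure that adaptively obtains $p^A$ averages, each with accuracy $k^{-A}$, can classify noticeably better than chance for every design. Nor can it reduce the predictors to a set of size $k^A$ that retains the important ones. This holds even when the predictors are binary, the labels are noiseless, the classifier is a decision list, and only the positions of the $k$ nonzero coefficients are unknown. The same conclusions hold for sparse logistic regression. Exhaustive search, in contrast, classifies accurately from $O(k\log p)$ observations.
\end{abstract}

\textit{Short title}: Limits of Sure Screening

\section{Introduction}

\subsection{Background}

Suppose that a label $Y\in\{\pm1\}$ depends on predictors $X\in\{0,1\}^p$ through
\begin{equation}\label{model}
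Y=\mathrm{sign}\,g(X),\qquad g(x)=\frac12+\sum_{l=1}^k(-1)^{l+1}2^{k-l}x_{j_l},
\end{equation}
where the distinct indices $j_1,\dots,j_k$ and the law of $X$ are unknown. Write $\cM_*=\{j_1,\dots,j_k\}$. The label is decided by the first of $X_{j_1},\dots,X_{j_k}$ that equals one. It is $-1$ if that predictor has an even position, and $+1$ otherwise. Thus (\ref{model}) is a sparse linear classifier with $|g|\ge1/2$. It is also a \emph{decision list}: an ordered sequence of instructions ``if $x_j=a$, output $y$'', followed by a default output. We shall also consider the logistic model
\begin{equation}\label{logit}
P(Y=1\mid X)=\{1+e^{-\Lambda g(X)}\}^{-1}
\end{equation}
with a known scale $\Lambda$.

The statistical problem is easy. There are at most $p^k$ classifiers of the form (\ref{model}). Hence, with high probability, any one of them that fits $O(\varepsilon^{-1}k\log p)$ observations has error at most $\varepsilon$. The difficulty is to find one without searching through all of them.

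\subsection{Dimensionality reduction}

Fan and Lv (2008) proposed to precede model selection by a cheap screening step. They proved that ranking by marginal correlation keeps all important variables, provided that these are marginally correlated with the response and collinearity is limited. They also introduced iterative screening to cope with designs that violate these conditions. Fan, Samworth and Wu (2009) and Fan and Song (2010) carried the approach to generalized linear models. Zhang, Jiang and Lan (2018) proved sure screening for iterative methods without the marginal condition, but still under conditions on the design. The question behind this line of work is the following.
\begin{itemize}
\item Can some procedure of polynomial cost, iterated as often as it likes, reduce $p$ predictors to $\mathrm{poly}(k,\log p)$ useful ones from $\mathrm{poly}(k,\log p)$ observations, whatever the design?
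\end{itemize}

In learning theory, prediction with these resources is called attribute-efficient learning. Whether decision lists can be learned in this way was asked by Blum (1990) and again by Valiant (1999). The algorithm of Rivest (1987) runs in polynomial time but needs at least of order $p$ observations. Winnow (Littlestone, 1988) needs $2^{O(k)}\log p$. Klivans and Servedio (2006) reduced this to $2^{\widetilde O(k^{1/3})}\log p$ at a cost of $p^{\widetilde O(k^{1/3})}$ operations. Long and Servedio (2006) obtained polynomial bounds for restricted designs.

On the negative side, Beigel (1994) and Servedio, Tan and Thaler (2012) bounded the weights of polynomials that represent (\ref{model}). Such bounds limit one family of algorithms. Servedio (2000) proved cryptographic hardness for specially built classes. Feldman (2014) asked for the answer in the statistical query model of Kearns (1998): can sparse linear classifiers, or at least decision lists, be learned from $\mathrm{poly}(p)$ averages of accuracy $1/\mathrm{poly}(k,\log p)$? The closest result known to us is that of Gollakota, Karmalkar and Klivans (2020). They give a negative answer when the labels may be arbitrary and only correlations with the label may be queried. For the Gaussian linear model, Buhai, Ding and Tiegel (2024) and Kelner, Koehler, Meka and Rohatgi (2024) give evidence of a quadratic gap in $k$. Chandrasekaran, Meka and Stavropoulos (2025) show that sparse regression is easy for arbitrary designs when the support is random.

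We prove that the answer to Feldman's question is no, for noiseless labels and unrestricted queries. The gap exceeds every polynomial, and it is present already in model (\ref{model}).

\subsection{Some insight on the difficulty}

It is not hard to make the important predictors marginally uncorrelated with $Y$. The first predictor $X_{j_1}$ determines $Y$ whenever it equals one, but this may happen too rarely to be seen. The effect of each later predictor can be cancelled by the earlier ones. Such cancellation, however, requires the important predictors to be strongly correlated with one another, and a procedure may find them from these correlations alone. A lower bound therefore needs a design with a superpolynomial number of candidate models that all look alike. The true one must not stand out in the average of any function fixed in advance. Building such a design is the main task of the paper.

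Section 2 describes the class of procedures. Section 3 constructs the design and explains its rationale. Section 4 states the results, and Section 5 discusses their limits. The Appendix contains the proofs.

\section{Screening by statistical queries}

\subsection{A class of screening methods}

A \emph{query} is a function $\phi:\{0,1\}^p\times\{\pm1\}\to[-1,1]$. A \emph{statistical query procedure} with tolerance $\tau$ submits queries one at a time, and for each receives some number within $\tau$ of $E\phi(X,Y)$. It may randomize, choose each query in the light of earlier answers, and compute without limit. It must succeed for all valid answers.

A sample of size $n$ estimates $N$ given averages to accuracy of order $(\log N/n)^{1/2}$. A tolerance of $1/\mathrm{poly}(k,\log p)$ is thus the counterpart of a sample of size $\mathrm{poly}(k,\log p)$. Marginal screening uses $O(p)$ averages. Screening on residuals, screening of interactions of bounded order, boosting (Freund and Schapire, 1997), and gradient methods for penalized logistic or hinge loss all proceed through successive averages. The model covers such methods to the extent that their success rests on the accuracy of those averages.

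\subsection{What a screening method should retain}

Under an arbitrary design, $\cM_*$ need not be identifiable, so asking for $\cM_*\subset\widehat\cM$ could be unfair. We ask for less. Call a set $\cM$ of $d\ge1$ predictors \emph{sufficient} if some decision list on these predictors has misclassification probability at most $1/(32d)$. Under (\ref{model}), every set containing $\cM_*$ is sufficient. Exhaustive search finds a sufficient set of size $k$ from $O(k^2\log p)$ observations.

\section{A least favorable design}

The design involves a hidden parameter $s$, called the \emph{secret}, and a random \emph{input} $\omega$ from which the predictors are computed. We write $[m]=\{1,\dots,m\}$.

\subsection{Readers}

A \emph{rule} with storage $H$ consists of a string $z(s)\in\{0,1\}^H$ and a function $\psi(\omega,z)\in\{+1,-1,\bot\}$ that does not depend on $s$. Its output is $\psi(\omega,z(s))$, and it \emph{fires} if the output is not $\bot$. A \emph{reader} is an ordered list of rules. It returns the output of the first rule that fires, and $\bot$ if there is none. Its \emph{size} is the number of its rules, and its storage is the largest storage of a rule.

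A reader with rules $(z_j,\psi_j)_{j\le K}$ and storage $H$ gives a model of the form (\ref{model}). Define $2K2^H$ predictors by
\begin{equation}\label{pred}
X_{j,z,y}(\omega)=\one\{\psi_j(\omega,z)=y\},\qquad j\in[K],\ z\in\{0,1\}^H,\ y=\pm1.
\end{equation}
They do not depend on $s$. The secret selects the $2K$ predictors
\[
X_{1,z_1(s),+1},\ X_{1,z_1(s),-1},\ \dots,\ X_{K,z_K(s),+1},\ X_{K,z_K(s),-1}.
\]
With these predictors, in this order, the classifier (\ref{model}) agrees with the reader whenever some rule fires.

The \emph{product} of several readers has one rule for each tuple of their rules, in lexicographic order. Such a rule fires if all its components fire, and it outputs the product of their outputs. Sizes multiply and storages add. If every factor has a firing rule, then the first tuple to fire is the tuple of the first firing rules. So the product reader returns the product of the outputs.

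\subsection{Aligned arrays}

Let $B\ge2$, $R$, $q$ and $h$ be positive integers, with $h$ a multiple of $q^{B^R}$. Put $\mathcal A=[B]^R$. The \emph{index set} with parameters $(q,R)$ is
\[
V=[q]^{\mathcal A}\times[\,qh/q^{|\mathcal A|}\,],\qquad |V|=qh .
\]
An index $v\in V$ has a coordinate $v(a)\in[q]$ for each $a\in\mathcal A$. Each \emph{cell} $V(a,w)=\{v:v(a)=w\}$ has $h$ elements.

An \emph{aligned array} $(v_{r,i})_{r\in[R],i\in[B]}$ is drawn as follows. First draw $W\in[q]^{\mathcal A}$ uniformly. Given $W$, draw the entries independently, with $v_{r,i}$ uniform on
\[
\{v\in V:\ v(a)=W(a)\text{ for all $a$ with }a_r=i\}.
\]
We call $r$ the \emph{round}. The array has two properties.
\begin{itemize}
\item[(P1)] In each round $r$, the indices $v_{r,1},\dots,v_{r,B}$ are independent and uniform on $V$. Indeed, they use disjoint sets of coordinates of $W$.
\item[(P2)] For each $a\in\mathcal A$, the indices $v_{1,a_1},\dots,v_{R,a_R}$ lie in the single cell $V(a,W(a))$.
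\end{itemize}

Now suppose that the input determines $b$ aligned arrays $(v_{\beta,r,i})$, one for each \emph{block} $\beta\in[b]$. Suppose also that the secret determines \emph{flags} $F_{\beta,r,i}:V\to\{0,1\}$. Say that block $\beta$ is \emph{flagged} in round $r$ if $F_{\beta,r,i}(v_{\beta,r,i})=1$ for some $i$. Say that round $r$ is \emph{clear} if at most $b/B$ blocks are flagged in it. When $b=1$, this means that all $B$ flags of the round are zero.

\begin{lemma}
{\em (Selection of a round).} Let $\cR_1,\dots,\cR_R$ be readers of size at most $K$ and storage at most $H$. There is a reader of size at most $R(qB^R)^bK$ and storage at most $bRh+H$ with the following property. If $r^*$ is the first clear round and $\cR_{r^*}$ does not return $\bot$, then it returns the output of $\cR_{r^*}$.
\end{lemma}

The point of the lemma is that the factor $q$ is paid once per block, however many rounds there are.

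\subsection{Three levels of tables}

Fix positive integers $B,R_1,R_2,R_3,b,h$, with $R_1$ even. Put
\[
Q=B^{R_3},\qquad q_1=Q,\quad q_2=Q^B,\quad q_3=Q^{B^2},
\]
and let $V_j$ be the index set with parameters $(q_j,R_j)$. A \emph{table} assigns a value $x(v)\in\{\pm1\}$ and a flag $F(v)\in\{0,1\}$ to each of its indices. Each table of level 1 or 2 is built from its own tables of the level below, which are used nowhere else.

\begin{itemize}
\item \emph{Level 0.} The index set is $V_1$. The values are independent fair signs, and $F(v)=1$ exactly when $x(v)=-1$. The values of all level-0 tables together form the secret $s$.

\item \emph{Level 1.} The index set is $V_2$. The table uses level-0 tables $x_{r,i}$, $r\in[R_1]$, $i\in[B]$. Each index $v$ carries an aligned array $(u_{r,i}(v))$ with entries in $V_1$. Put
\[
\chi_r(v)=(-1)^r\prod_{i=1}^Bx_{r,i}(u_{r,i}(v)).
\]
Let $x(v)=\chi_1(v)$, and let $F(v)=0$ exactly when $\chi_1(v)=\dots=\chi_{R_1}(v)$. The reader of the table takes $v$ as input. It is given by Lemma 1 with one block, where $\cR_r$ is the single rule that always outputs $(-1)^r$.

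\item \emph{Level 2.} The index set is $V_3$. The table uses level-1 tables $x_{r,i}$, $r\in[R_2]$, $i\in[B]$. Each index $v$ carries an aligned array $(u_{r,i}(v))$ with entries in $V_2$. Let $r^*$ be the first clear round of this array, or $r^*=R_2$ if there is none, and put
\[
x(v)=\prod_{i=1}^Bx_{r^*,i}(u_{r^*,i}(v)).
\]
The reader is given by Lemma 1 with one block, where $\cR_r$ is the product of the readers of the tables $x_{r,i}$ at the indices $u_{r,i}(v)$. Let $F(v)=0$ exactly when this reader returns $x(v)$.
\end{itemize}
The arrays $u(v)$ are drawn once, independently for all tables and indices, and are then held fixed. We call them the \emph{public arrays}. Rules may depend on them.

\subsection{The observations}

Take level-2 tables $(x_{\beta,r,i},F_{\beta,r,i})$ for $\beta\in[b]$, $r\in[R_3]$, $i\in[B]$. An input $\omega$ consists of $b$ aligned arrays $(v_{\beta,r,i})$ with entries in $V_3$, together with signs $c_1,\dots,c_{R_3}$. Put
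\[
\xi_r(s,\omega)=\prod_{\beta=1}^b\prod_{i=1}^Bx_{\beta,r,i}(v_{\beta,r,i}).
\]
Under the \emph{null law} $P_0$, the arrays, the signs and the label $Y$ are independent, and the signs and label are fair. Under $P_s$, the arrays and $Y$ are drawn in the same way, but $c_r=Y\xi_r(s,\omega)$ for every $r$. The density of $P_s$ with respect to $P_0$ is
\begin{equation}\label{dens}
1+\Delta_s=\prod_{r=1}^{R_3}(1+Yc_r\xi_r).
\end{equation}

It remains to define a reader for $Y$. For block $\beta$ in round $r$, form a \emph{block reader} from two kinds of rules. It begins with $q_3^B$ \emph{direct} rules. Fix any $a_0\in[B]^{R_3}$. The direct rule labelled $(w_1,\dots,w_B)$ stores the values and flags of table $(\beta,r,i)$ on the cell $V_3(a_0,w_i)$, for each $i$. It fires if every $v_{\beta,r,i}$ lies in its cell and the block is flagged. It then outputs $\prod_ix_{\beta,r,i}(v_{\beta,r,i})$. After the direct rules comes the product of the $B$ level-2 readers. The block reader always returns $\prod_ix_{\beta,r,i}(v_{\beta,r,i})$, and its first firing rule is direct exactly when the block is flagged.

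Let $\cR_r$ be the product of the $b$ block readers of round $r$, with its output multiplied by $c_r$, and with every tuple containing more than $b/B$ direct rules deleted. In a clear round the first firing tuple has not been deleted, so $\cR_r$ returns $c_r\xi_r$. Lemma 1, applied to $\cR_1,\dots,\cR_{R_3}$, gives the \emph{final reader}. Under $P_s$ it returns $Y$ whenever some round is clear. The predictors are defined from the final reader by (\ref{pred}), and $f_s$ denotes the resulting classifier of the form (\ref{model}).

\subsection{Rationale of the design}

A product of $B$ table entries at independent indices is hard to predict from a few stored cells. Level 1 reads such a product without storing its factors. It finds a round in which all factors equal $+1$, and needs only one entry from each earlier round to pass over it. This works only when the rounds agree. Level 2 therefore searches for entries whose rounds agree, and it does so without favoring either sign. The result is a table that is hard to predict but cheap to read, apart from a small fraction of flagged entries. The $R_3$ rounds of an observation make it very unlikely that the flagged entries prevent decoding. In the end, each block multiplies the length of the list by $Q^{O(B^2)}$ and divides the visible correlations by $Q^{\Omega(B^3)}$. Taking $B$ large gives the gap.

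Several ideas here have earlier sources. Passing the errors of one stage of a list to the next stage appears in the dual polynomials of Bun and Thaler (2015). The link between such polynomials and secret sharing is due to Bogdanov, Ishai, Viola and Williamson (2016). Tables whose entries are local functions of a secret follow Goldreich (2000), and were used for hardness of learning by Daniely and Vardi (2021). To our knowledge, the aligned arrays and their use with stored flags are new.

\section{Asymptotic analysis}

\subsection{Assumptions}

Fix any $A\ge1$. The constant $C$ below depends only on $A$, and is taken large enough.

\smallskip
\textbf{Condition 1.} $k\ge C$ and $p\ge k^C$.

\smallskip
\textbf{Condition 2.} The procedure makes at most $p^A$ queries, with tolerance $k^{-A}$.

\smallskip
Condition 1 allows $k$ to range from a constant up to a power of $p$. It includes $k=\lceil(\log p)^\epsilon\rceil$ for each fixed $\epsilon>0$ and all large $p$. With $n=k^A$, this is the regime $\log p=O(n^\xi)$ studied by Fan and Lv (2008).

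\subsection{Failure of prediction and of sure screening}

\begin{theorem}
{\em (Failure of prediction).} Under Conditions 1 and 2, for every procedure that returns a classifier $\widehat f$, there are a law satisfying (\ref{model}) and valid answers for which
\[
P\{\widehat f(X)\ne Y\}\ge\tfrac12-k^{-A}
\]
with probability at least $1-1/k$ over the randomness of the procedure.
\end{theorem}

No restriction is placed on the form of $\widehat f$. Taking $k=\lceil\log p\rceil$ shows that no procedure learns decision lists from $\mathrm{poly}(p)$ queries of tolerance $1/\mathrm{poly}(k,\log p)$. The same is then true of sparse linear classifiers on $\{0,1\}^p$. This answers the question of Feldman (2014).

\begin{theorem}
{\em (Failure of sure screening).} Under Conditions 1 and 2, for every procedure that returns a nonempty set $\widehat\cM$ of at most $k^A$ predictors, there are a law satisfying (\ref{model}) and valid answers for which
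\[
P(\widehat\cM\text{ is sufficient})\le1/k,\qquad\text{and hence}\qquad P(\cM_*\subset\widehat\cM)\le1/k .
\]
\end{theorem}

Both theorems remain true with (\ref{logit}) in place of (\ref{model}), for any $\Lambda\ge2\log(8k^{A+1})$. The proof covers the two models together. So conditions on the design or on the size of the coefficients cannot be removed from the theory of screening for generalized linear models by any polynomial amount of iteration on averages.

\subsection{Statistics of low order}

Some screening methods, such as those based on distance correlation (Li, Zhong and Zhu, 2012), are built from statistics that involve several observations at a time. The next result concerns actual samples. Say that a statistic has \emph{order} $m$ if it is a sum of terms that each depend on at most $m$ observations.

\begin{theorem}
{\em (Failure of low-order statistics).} Under Condition 1, there are a family of laws $P_s$ and a law $P_0$, under which $Y$ is independent of $X$, with the following property. Let $s$ be uniform, and draw $n\le k^A$ independent observations from $P_s$. With probability at least $1-1/k$, all of them satisfy one model of the form (\ref{model}). Yet every statistic $T$ of order at most $A\log p/\log k$ satisfies
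\[
|E\,T-E_0T|\le k^{-1}\{\mathrm{var}_0(T)\}^{1/2},
\]
where $E_0$ and $\mathrm{var}_0$ refer to a sample of size $n$ from $P_0$.
\end{theorem}

All three theorems follow from the properties of the design in Section 3, which we now state. For two secrets, put $\rho(s,s')=E_0(\Delta_s\Delta_{s'})$.

\begin{theorem}
{\em (Properties of the design).} For every $\alpha\ge1$ there is a constant $C$ such that the following holds for $k\ge C$ and $p\ge k^C$. The parameters and public arrays can be chosen so that there are $p$ predictors, each $f_s$ has the form (\ref{model}) with $k$ indices, and, for independent uniform secrets $s$ and $s'$,
\begin{itemize}
\item[(a)] $E_s\,P_s\{Y\ne f_s(X)\}\le k^{-\alpha}$;
\item[(b)] $\{E_{s,s'}\,\rho(s,s')^t\}^{1/t}\le k^{-\alpha}$ for some even integer $t\ge\alpha\log p/\log k$.
\end{itemize}
\end{theorem}

\section{Concluding remarks}

For sparse classification with an arbitrary design, statistical queries of polynomial number and accuracy can neither predict nor screen, although a small sample contains all the information needed. The result is unconditional, and it holds for one fixed pattern of coefficients.

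Three limits should be stated. First, the theorems concern statistical queries and statistics of low order. They do not settle Blum's question for every polynomial-time algorithm, since an unconditional result of that kind would imply $\mathrm P\ne\mathrm{NP}$. Second, the law of $X$ in our family depends on the secret. The proof therefore says nothing about procedures that know this law exactly, as they would from unlimited unlabeled data. Third, $C$ grows extremely fast with $A$. The lower bound exceeds every polynomial in $k$ but is far from the known upper bounds, and it makes no prediction at practical sample sizes. The exact rate and the case of a known design are natural next questions.

\appendix
\section{Appendix}

\subsection{Proof of Theorems 1 and 2}

Apply Theorem 4 with $\alpha=2A+5$, and put $\tau=k^{-A-1}$. We may assume $k\ge32$. Let $P_s^*$ be the law under which $X$ is distributed as under $P_s$, and $Y$ follows (\ref{model}) or (\ref{logit}) with the indices of $f_s$.

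\textbf{Step 1.}\quad We show that, for any family $\Phi$ of at most $7p^A$ queries, all but a fraction $1/k$ of the secrets satisfy
\begin{equation}\label{close}
|E_{P_s^*}\phi-E_0\phi|\le\tau\qquad\text{for all }\phi\in\Phi .
\end{equation}
The argument is the usual one for statistical queries; see Feldman, Grigorescu, Reyzin, Vempala and Xiao (2017) and Brennan, Bresler, Hopkins, Li and Schramm (2021).

Fix $\phi$. Let $S$ be the set of secrets with $E_0(\phi\Delta_s)>\tau/2$, and let $\mu$ be its probability. If $\mu>0$, the Cauchy--Schwarz and H\"older inequalities give
\[
\tau^2/4\le E_0\big[\{E(\Delta_s\mid s\in S)\}^2\big]=E\{\rho(s,s')\mid s,s'\in S\}\le k^{-\alpha}\mu^{-2/t}.
\]
Hence $\mu\le(4k^{-3})^{t/2}\le k^{-t}\le p^{-\alpha}$. The same bound holds for $-\phi$. So $|E_{P_s}\phi-E_0\phi|\le\tau/2$ for all $\phi\in\Phi$, except for a fraction $14p^{A-\alpha}\le1/(2k)$ of the secrets.

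By (a) and Markov's inequality, $P_s\{Y\ne f_s(X)\}\le\tau/8$ except for a fraction $8k^{A+1-\alpha}\le1/(2k)$ of the secrets. Also $P_s^*\{Y\ne f_s(X)\}\le\tau/8$. This probability is zero under (\ref{model}), and it is at most $e^{-\Lambda/2}$ under (\ref{logit}). For the remaining secrets, the laws of $(X,Y)$ under $P_s$ and $P_s^*$ are therefore within $\tau/4$ in total variation. Their expectations of a query differ by at most $\tau/2$, which proves (\ref{close}).

\textbf{Step 2.}\quad Under $P_s^*$, answer each query $\phi$ by $E_0\phi$ if this is valid, and by its true mean otherwise. Fix the random bits of the procedure, and consider its run when every answer is $E_0\phi$. This run does not depend on $s$. Put its queries into $\Phi$. Whenever (\ref{close}) holds, the actual run coincides with it.

For Theorem 1, add to $\Phi$ the query $y\widehat f(x)$, where $\widehat f$ is the output of this run. Its null mean is zero. So (\ref{close}) implies that $\widehat f$ has error at least $(1-\tau)/2$. Averaging over the random bits, we find a secret for which this happens with probability at least $1-1/k$.

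\textbf{Step 3.}\quad For Theorem 2, let $\widehat\cM$ be the output of the same run, and let $d=|\widehat\cM|$. We adapt the algorithm of Rivest (1987). Consider the $2d$ sets $\{x:x_j=a\}$ with $j\in\widehat\cM$ and $a\in\{0,1\}$. Start from $G=\{0,1\}^p$. As long as some set $D$ not yet removed has $P_0(X\in D\cap G)\le1/(8d)$, remove it and replace $G$ by $G\setminus D$. At the end, $P_0(X\in G)\ge3/4$.

Let $\mathcal D$ consist of the sets not removed, together with the whole space. Every $D\in\mathcal D$ has $P_0(X\in D\cap G)>1/(8d)$. Add to $\Phi$ the queries $\one_{D\cap G}(x)$ and $y\one_{D\cap G}(x)$ for $D\in\mathcal D$. There are at most $4d+2\le6p^A$ of them.

Take any decision list on $\widehat\cM$. Let $D$ be the set tested by its first instruction whose set was not removed, or the whole space if there is no such instruction. The sets tested earlier are disjoint from $G$. Hence the list equals a constant $y_0$ on $D\cap G$. Under (\ref{close}), its error is at least
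\[
\tfrac12E_{P_s^*}\{(1-y_0Y)\one_{D\cap G}(X)\}>\tfrac12\Big(\frac1{8d}-2\tau\Big)\ge\frac1{32d},
\]
because $\tau\le1/(32d)$. Thus $\widehat\cM$ is not sufficient. Any set of size $d$ containing $\cM_*$ is sufficient, since $f_s$ has error at most $\tau/8$. Averaging over the random bits as in Step 2 completes the proof.

\subsection{Proof of Theorem 3}

Apply Theorem 4 with $\alpha=A+3$. The first assertion follows from (a) and a union bound. For the second, write $Z_i=(\omega_i,Y_i)$. The likelihood ratio of the sample is
\[
\sum_{I\subset[n]}L_I,\qquad L_I=E_s\prod_{i\in I}\Delta_s(Z_i).
\]
Since $E_0\Delta_s=0$, the terms $L_I$ are orthogonal. Moreover, $L_I$ is orthogonal to every function that omits an observation in $I$. By (b), $E_0L_I^2=E\rho^{|I|}\le k^{-\alpha|I|}$ for $|I|\le t$. As $T$ has order at most $t$,
\[
|E\,T-E_0T|^2=\Big|\sum_{1\le|I|\le t}E_0\{(T-E_0T)L_I\}\Big|^2
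\le\mathrm{var}_0(T)\sum_{j\ge1}(nk^{-\alpha})^j\le k^{-2}\,\mathrm{var}_0(T).
\]

\subsection{Proof of Theorem 4}

\textbf{Step 1. Choice of the constants.}\quad Put $B=\lceil500\alpha\rceil$ and $\eta=2^{-B}B^{-B^4-1}$. Choose an even $R_1$, and then $R_2$, so large that
\begin{equation}\label{eta}
B(1-2^{1-B})^{R_1/2}+(1-2^{(1-R_1)B})^{R_2}\le\eta .
\end{equation}
Next take $R_3\ge4\alpha$ large in terms of $B,R_1,R_2$. The phrase ``for large $R_3$'' below refers to this choice, and never involves $b$ or $h$. Let $h_0$ be a constant such that $V_1,V_2,V_3$ are defined whenever $h$ is a multiple of $h_0$.

Given $k$ and $p$, put $b=\lfloor\log k/(5B^2\log Q)\rfloor$. Let $h$ be the largest multiple of $h_0$ with $2R_3bh\le\frac12\log_2p$. Note that $b\le\log_2k$. If $C$ is large enough, then $b\ge1$ and $h\ge h_0$, so that
\begin{equation}\label{kb}
Q^{5B^2b}\le k\le Q^{10B^2b},\qquad h\ge\frac{\log_2p}{8R_3b}.
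\end{equation}
Set $t=2R_3^2h$. Then $t\ge R_3\log_2p/(4b)\ge\alpha\log p/\log k$. For large $R_3$, we also have $t\le Q^{1/2}h$.

\textbf{Step 2. Size of the model.}\quad By Lemma 1, the readers of levels 1 and 2 have sizes and storages at most
\begin{align*}
K_1&=R_1q_1B^{R_1}, & H_1&=R_1h,\\
K_2&=R_2q_2B^{R_2}K_1^B=c\,Q^{2B}, & H_2&=R_2h+BH_1,
\end{align*}
where $c$ depends only on $B,R_1,R_2$. A block reader has storage at most $\max(2Bh,BH_2)=BH_2$. In the top-level reader $\cR_r$, a tuple has at most $b/B$ direct components. So its size is at most $2^b(q_3^B)^{b/B}K_2^{Bb}$. The final reader therefore has size and storage at most
\[
K_3=R_3(q_3Q)^b(2q_3K_2^B)^b=R_3(2c^BQ^{4B^2+1})^b,\qquad H_3=b(R_3h+BH_2).
\]
For large $R_3$, we get $2K_3\le Q^{5B^2b}\le k$ and $H_3\le2R_3bh\le\frac12\log_2p$. Thus (\ref{pred}) defines at most $k\sqrt p\le p-k$ predictors. Add predictors that are identically zero until there are $p$. Append some of these to each list, so that it has exactly $k$ indices.

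\textbf{Step 3. Proof of (a).}\quad Fix any public arrays. In this step, probabilities refer to the secret.

\emph{Step 3.1. Level 1.}\quad For a given index $v$, the $R_1B$ signs $x_{r,i}(u_{r,i}(v))$ come from different tables, so they are independent and fair. Hence $P\{F(v)=0\}=2^{1-R_1}$. Suppose that $F(v)=0$ and that some round is clear. In a clear round all $B$ signs equal $+1$, so $(-1)^r=\chi_r(v)=x(v)$, and the reader is correct.

Now condition on $F(v)=0$ and on $x(v)$. The rounds remain independent. In each of the $R_1/2$ rounds with $(-1)^r=x(v)$, the signs are uniform among the $2^{B-1}$ patterns with product $+1$. So, given $F(v)=0$, the reader fails with probability at most $(1-2^{1-B})^{R_1/2}$.

\emph{Step 3.2. Level 2.}\quad The rounds are clear independently, each with probability $2^{(1-R_1)B}$. Given that $r$ is the first clear round, its $B$ entries are conditioned only on having flag zero. If their readers are all correct, then so is the level-2 reader. By Step 3.1 and (\ref{eta}), we have $P\{F(v)=1\}\le\eta$ for every index $v$ of a level-2 table.

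\emph{Step 3.3. An observation.}\quad The law of the arrays in $\omega$ does not depend on $s$, so we may fix them. The flags $F_{\beta,r,i}(v_{\beta,r,i})$ belong to different tables and are independent. A round fails to be clear with probability at most
\[
2^b(B\eta)^{b/B}=B^{-B^3b}.
\]
All $R_3$ rounds fail with probability at most $Q^{-B^3b}$. By (\ref{kb}), this is at most $k^{-B/10}\le k^{-\alpha}$. If some round is clear, then $Y=f_s(X)$. This proves (a).

\textbf{Step 4. A product of $t$ entries of one table.}\quad Consider one level-2 table $x$ with random public arrays. Draw $v^1,\dots,v^t$ independently and uniformly from $V_3$. We show that
\begin{equation}\label{theta}
\theta:=P\Big\{E_s\prod_{j=1}^tx(v^j)\ne0\Big\}\le Q^{-B^2t/25},
\end{equation}
where the probability refers to the draws and the public arrays.

For each $(r,i)\in[R_2]\times[B]$, draw $j$ uses one index of the level-1 table $(r,i)$. For each $(r',i')\in[R_1]\times[B]$, that index in turn uses one position of the level-0 table $(r,i,r',i')$. Call this position \emph{private} if no other draw uses the same position of the same table. Call draw $j$ \emph{free} if
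\[
\text{for every $r$ there is an $i$ such that, for every $r'$, some $i'$ gives a private position.}
\]

\emph{Step 4.1. A free draw makes the mean zero.}\quad Suppose that draw $j$ is free. Choose one such $i$ for each $r$, and one such $i'$ for each pair $(r,r')$. Reverse the secret signs at these $R_1R_2$ private positions. In each chosen level-1 entry, every $\chi_{r'}$ changes sign. Its value therefore changes sign, while its flag does not change. The other level-1 entries used by draw $j$ are unaffected. So $r^*$ is unchanged, and exactly one factor in each round changes sign. Hence $x(v^j)$ changes sign. The values $x(v^{j'})$ for $j'\ne j$ are unaffected, because the positions are private. The reversal preserves the law of $s$, so $E_s\prod_jx(v^j)=0$.

\emph{Step 4.2. Some draw is free with high probability.}\quad Say that the level-1 entry $(r,i)$ of draw $j$ is \emph{early} if, for some $r'$, at least $B/2$ of its positions in round $r'$ are used by draws before $j$. Say that draw $j$ is \emph{early} if, for some $r$, at least $B/2$ of its entries in round $r$ are early. Define \emph{late} in the same way, using the draws after $j$.

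If draw $j$ is not free, then there is an $r$ for which each of the $B$ entries has a round with no private position. Each of these entries is early or late, so draw $j$ is early or late. Consequently, if no draw is free, then at least $t/2$ draws are early or at least $t/2$ are late. By symmetry, these two events have the same probability.

Reveal the draws in order, each together with the public arrays that it uses. Condition on everything revealed before draw $j$. The index $v^j$ repeats an earlier one with probability at most $t/|V_3|$. Otherwise its array is fresh. Fix $r$. By (P1), the $B$ level-1 indices in round $r$ are independent and uniform. Each repeats an earlier index of its table with probability at most $t/|V_2|$. If it does not, then its own array is fresh, and by (P1) its $B$ positions in any one round are independent and uniform. So each of the $B$ entries is early with probability at most
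\[
\varepsilon_1=\frac t{|V_2|}+R_12^B\Big(\frac t{|V_1|}\Big)^{B/2}.
\]
These $B$ events are independent, since the entries belong to different tables. Thus draw $j$ is early with conditional probability at most
\[
\varepsilon_2=\frac t{|V_3|}+R_22^B\varepsilon_1^{B/2}.
\]
Recall that $t\le Q^{1/2}h$ and $|V_j|=q_jh$. For large $R_3$, it follows that
\begin{align*}
\varepsilon_1&\le Q^{1/2-B}+R_12^BQ^{-B/4}\le Q^{-B/5},\\
\varepsilon_2&\le Q^{1/2-B^2}+R_22^BQ^{-B^2/10}\le Q^{-B^2/11}.
\end{align*}
A union bound over the sets of $t/2$ draws gives $\theta\le2\cdot2^t\varepsilon_2^{t/2}$. For large $R_3$, this implies (\ref{theta}).

\textbf{Step 5. Proof of (b).}\quad Expand (\ref{dens}). Under $P_0$, the signs $c_r$ are fair and independent of everything else, and $\xi_r$ depends on $\omega$ only through the arrays. Hence
\[
\rho(s,s')=\sum_{\emptyset\ne I\subset[R_3]}\rho_I(s,s'),\qquad
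\rho_I(s,s')=E_0\prod_{r\in I}\xi_r(s,\omega)\xi_r(s',\omega).
\]
With $t$ independent inputs $\omega^1,\dots,\omega^t$ from $P_0$, we have
\[
E_{s,s'}\rho_I^t=E_{\omega^1,\dots,\omega^t}\prod_{r\in I}\prod_{\beta,i}\Big\{E_s\prod_{j=1}^tx_{\beta,r,i}(v^j_{\beta,r,i})\Big\}^2,
\]
because different tables depend on disjoint parts of the secret. Every factor lies in $[0,1]$. Keep only the $bB$ factors of one round $r\in I$. By (P1), the indices $v^j_{\beta,r,i}$ in that round are independent and uniform over all $(j,\beta,i)$. The public arrays of different tables are also independent. So, by Step 4, the mean of $E_{s,s'}\rho_I^t$ over the public arrays is at most $\theta^{bB}$.

There are fewer than $2^{R_3}\le Q$ sets $I$. We can therefore fix public arrays for which $\sum_IE_{s,s'}\rho_I^t\le Q\theta^{bB}$. Minkowski's inequality, (\ref{theta}) and (\ref{kb}) then give
\[
(E_{s,s'}\rho^t)^{1/t}\le Q\,(Q\theta^{bB})^{1/t}\le Q^{2-B^3b/25}\le Q^{-B^3b/50}\le k^{-B/500}\le k^{-\alpha}.
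\]
Steps 2 and 3 hold for all public arrays, so the proof is complete.

\subsection{Proof of Lemma 1}

A \emph{witness} is a choice of $(a^\beta,w^\beta)\in[B]^R\times[q]$ for each block $\beta$. There are $(qB^R)^b$ witnesses. For every $\beta$ and $r$, a witness stores the restriction of $F_{\beta,r,a^\beta_r}$ to the cell $V(a^\beta,w^\beta)$. This takes $bRh$ bits.

The witness is \emph{active} if $v_{\beta,r,a^\beta_r}\in V(a^\beta,w^\beta)$ for all $\beta$ and $r$. It \emph{rejects} round $r$ if it is active and $F_{\beta,r,a^\beta_r}(v_{\beta,r,a^\beta_r})=1$ for more than $b/B$ blocks $\beta$. Both properties can be decided from the input and the stored bits.

No witness rejects a clear round. On the other hand, some witness rejects all the rounds that are not clear. To find it, let $a^\beta_r$ point to a flag equal to one whenever block $\beta$ is flagged in round $r$. By (P2), there is then a choice of the $w^\beta$ that makes the witness active.

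The new reader has one rule for each triple consisting of a round $r$, a rule of $\cR_r$ and a witness. The triple fires if the rule of $\cR_r$ fires and the witness rejects all rounds before $r$. It gives the output of that rule. Order the triples by decreasing $r$, then by the order within $\cR_r$, and then arbitrarily. The bounds on size and storage follow.

No triple with $r>r^*$ fires, because round $r^*$ cannot be rejected. Some witness rejects all rounds before $r^*$. Hence the first triple to fire contains the first firing rule of $\cR_{r^*}$. This proves the lemma.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}\small
\item Beigel, R. (1994). Perceptrons, PP, and the polynomial hierarchy. \emph{Comput. Complexity} \textbf{4}, 339--349.
\item Blum, A. (1990). Learning Boolean functions in an infinite attribute space. \emph{Proc. STOC}.
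\item Bogdanov, A., Ishai, Y., Viola, E. and Williamson, C. (2016). Bounded indistinguishability and the complexity of recovering secrets. \emph{Proc. CRYPTO}.
\item Brennan, M., Bresler, G., Hopkins, S., Li, J. and Schramm, T. (2021). Statistical query algorithms and low-degree tests are almost equivalent. \emph{Proc. COLT}.
\item Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103.
\item Bun, M. and Thaler, J. (2015). Hardness amplification and the approximate degree of constant-depth circuits. \emph{Proc. ICALP}.
\item Chandrasekaran, G., Meka, R. and Stavropoulos, K. (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.
\item Daniely, A. and Vardi, G. (2021). From local pseudorandom generators to hardness of learning. \emph{Proc. COLT}.
\item Fan, J. and Lv, J. (2008). Sure independence screening for ultrahigh dimensional feature space. \emph{J. R. Statist. Soc.} B \textbf{70}, 849--911.
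\item Fan, J., Samworth, R. and Wu, Y. (2009). Ultrahigh dimensional feature selection: beyond the linear model. \emph{J. Mach. Learn. Res.} \textbf{10}, 2013--2038.
\item Fan, J. and Song, R. (2010). Sure independence screening in generalized linear models with NP-dimensionality. \emph{Ann. Statist.} \textbf{38}, 3567--3604.
\item Feldman, V. (2014). Open problem: the statistical query complexity of learning sparse halfspaces. \emph{Proc. COLT}.
\item Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S. and Xiao, Y. (2017). Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM} \textbf{64}.
\item Freund, Y. and Schapire, R. (1997). A decision-theoretic generalization of on-line learning and an application to boosting. \emph{J. Comput. System Sci.} \textbf{55}, 119--139.
\item Goldreich, O. (2000). Candidate one-way functions based on expander graphs. ECCC TR00-090.
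\item Gollakota, A., Karmalkar, S. and Klivans, A. (2020). The polynomial method is universal for distribution-free correlational SQ learning. arXiv:2010.11925.
\item Kearns, M. (1998). Efficient noise-tolerant learning from statistical queries. \emph{J. ACM} \textbf{45}, 983--1006.
\item Kelner, J., Koehler, F., Meka, R. and Rohatgi, D. (2024). Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409.
\item Klivans, A. and Servedio, R. (2006). Toward attribute efficient learning of decision lists and parities. \emph{J. Mach. Learn. Res.} \textbf{7}, 587--602.
\item Li, R., Zhong, W. and Zhu, L. (2012). Feature screening via distance correlation learning. \emph{J. Amer. Statist. Assoc.} \textbf{107}, 1129--1139.
\item Littlestone, N. (1988). Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Mach. Learn.} \textbf{2}, 285--318.
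\item Long, P. and Servedio, R. (2006). Attribute-efficient learning of decision lists and linear threshold functions under unconcentrated distributions. \emph{Proc. NIPS}.
\item Rivest, R. (1987). Learning decision lists. \emph{Mach. Learn.} \textbf{2}, 229--246.
\item Servedio, R. (2000). Computational sample complexity and attribute-efficient learning. \emph{J. Comput. System Sci.} \textbf{60}, 161--178.
\item Servedio, R., Tan, L.-Y. and Thaler, J. (2012). Attribute-efficient learning and weight-degree tradeoffs for polynomial threshold functions. \emph{Proc. COLT}.
\item Valiant, L. (1999). Projection learning. \emph{Mach. Learn.} \textbf{37}, 115--130.
\item Zhang, N., Jiang, W. and Lan, Y. (2018). On the sure screening properties of iteratively sure independence screening algorithms. arXiv:1812.01367.
\end{list}

\end{document}
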